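# Brinkman's law for planar compressible Navier–Stokes flow at fixed Mach number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We homogenize the time-dependent compressible Navier–Stokes equations in a planar domain with holes of critical size, at fixed Mach number. For every adiabatic exponent $\gamma>2$ and finite-energy data of any size, weak solutions converge along a subsequence to a weak solution of a compressible Navier–Stokes–Brinkman system. The holes may fill the domain or form a thin layer, which gives an effective interface law. The friction coefficient is $4\pi\mu(\mu+\eta)/(2\mu+\eta)$, where $\mu$ and $\eta$ are the shear and bulk viscosities. It is strictly smaller than the incompressible value $4\pi\mu$.

## 1. Introduction

### 1.1 Known results

For incompressible flow past many small holes, Allaire [1], following Cioranescu and Murat [6], found three regimes. Tiny holes have no effect, large holes give Darcy's law, and holes of critical size give Brinkman's friction term. For holes at distance $\varepsilon$, the critical radius is $\varepsilon^3$ in space and $e^{-c/\varepsilon^2}$ in the plane.

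For compressible flow the following is known.

- **Subcritical holes** have no effect. See [8, 15, 19] in space, [4, 18] in the plane, and [5] for a hard-sphere pressure. The closest result to ours is that of Nečasová and Oschmann [17], who treat the planar time-dependent problem with $\gamma>2$ and radius $e^{-\varepsilon^{-b}}$, $b>2$.
- **Holes comparable to their spacing** give Darcy's law [16, 13, 11].
- **Critical holes** have been treated only together with a rapidly vanishing Mach number, so that the limit is incompressible. This was done in space by Bella and Oschmann [3] and by Bella, Lemming, Marziani and Oschmann [2].

To my knowledge, the critical case at fixed Mach number has been open in every dimension. Discussing the three-dimensional problem, Höfer, Nečasová and Oschmann [13, §1.3] call a range of sizes including the critical one "completely open". They observe that the flow is not locally incompressible near critical holes, and write that "it does not seem to be possible to obtain a Brinkman type compressible homogenization limit".

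Local incompressibility also fails in the plane. We show that a Brinkman limit nevertheless exists there, and we identify it. The three-dimensional problem and the range $\gamma\le2$ are not settled here.

### 1.2 Setting

Let $\Omega\subset\mathbb R^2$ be a bounded smooth domain. Let $a\to0$ along a sequence and put $L=\log(1/a)$. The holes $\mathcal O_i\subset\overline B(x_i,a)$, $1\le i\le N$, depend on $a$. Each is the closure of a smooth simply connected domain containing a disc of radius $c_0a$, with $c_0>0$ fixed. Set
$$\Omega_a=\Omega\setminus\bigcup_i\mathcal O_i,\qquad \sigma_a=\frac1L\sum_i\delta_{x_i}.$$

**Hypothesis (H).** There are $\alpha\in(0,1]$ and $C$ such that, with $d=L^{-1/\alpha}$, the discs $B(x_i,d)$ are disjoint and lie in $\Omega$, and
$$\sigma_a(B(x,r))\le Cr^\alpha\qquad(x\in\mathbb R^2,\ r\ge d).$$
Moreover, $\sigma_a$ converges weakly to a measure $\sigma$.

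Fix $\mu>0$, $\eta\ge0$, $c_p>0$ and $f\in L^\infty((0,T)\times\Omega)$. Put
$$p=c_p\rho^\gamma,\qquad \mathbb S(\nabla u)=\mu(\nabla u+\nabla u^T-\operatorname{div}u\,I)+\eta\operatorname{div}u\,I,\qquad \mathbb T=\mathbb S(\nabla u)-pI.$$
In $(0,T)\times\Omega_a$ we consider
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)=\operatorname{div}\mathbb T+\rho f,\qquad u|_{\partial\Omega_a}=0.\tag{1}$$

Functions are extended by zero, and $L^qX$ means $L^q(0,T;X)$. A *finite energy weak solution* with initial density $\rho_0$ and momentum $m_0$ has $0\le\rho\in L^\infty L^\gamma$ and $u\in L^2H_0^1(\Omega_a)$. It satisfies the continuity equation weakly on $[0,T)\times\mathbb R^2$ and the momentum equation weakly on $[0,T)\times\Omega_a$. For a.e. $\tau$ it also satisfies
$$\int\Big(\frac{\rho|u|^2}2+\frac p{\gamma-1}\Big)(\tau)+\int_0^\tau\!\!\int\mathbb S(\nabla u):\nabla u\le\int\Big(\frac{|m_0|^2}{2\rho_0}+\frac{c_p\rho_0^\gamma}{\gamma-1}\Big)+\int_0^\tau\!\!\int\rho f\cdot u.\tag{2}$$
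Such solutions exist [14, 10]. We assume that the data satisfy
$$\rho_{0,a}\to\rho_0\ \text{in }L^\gamma,\qquad m_{0,a}\rightharpoonup m_0\ \text{in }L^{2\gamma/(\gamma+1)},\qquad \int\frac{|m_{0,a}|^2}{\rho_{0,a}}\to\int\frac{|m_0|^2}{\rho_0}<\infty.\tag{3}$$

### 1.3 The result

**Theorem 1.** *Let $\gamma>2$, assume (H) and (3), and let $(\rho_a,u_a)$ be finite energy weak solutions of (1). Along a subsequence,*
$$\rho_a\to\rho\ \text{ in }L^q((0,T)\times\Omega)\ \ (1\le q<\gamma),\qquad u_a\rightharpoonup u\ \text{ in }L^2H^1_0(\Omega).$$
*The limit is a weak solution in $[0,T)\times\Omega$, with data $(\rho_0,m_0)$, of*
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\kappa\,u\,\sigma=\operatorname{div}\mathbb T+\rho f,\tag{4}$$
*where*
$$\boxed{\ \kappa=\frac{4\pi\mu(\mu+\eta)}{2\mu+\eta}\ }$$
*It satisfies (2) with $\kappa\int_0^\tau\!\int|u|^2\,d\sigma\,dt$ added on the left.*

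The trace of $u$ in $L^2(\sigma)$ is provided by Lemma 2. Three special cases are:

1. **Brinkman's law.** Take a square lattice of spacing $\varepsilon$, at distance at least $\varepsilon$ from $\partial\Omega$, with $\varepsilon^2L\to c\in(0,\infty)$. Then (H) holds with $\alpha=1$, and the friction term is $(\kappa/c)u$.
2. **A thin porous layer.** Take holes at spacing $\varepsilon$ along a smooth compact curve $\Sigma\subset\Omega$, with $\varepsilon L\to c\in(0,\infty)$. Then (H) holds with $\alpha=1/2$. The limit is the compressible Navier–Stokes system off $\Sigma$, with the weak form of the interface law $[u]=0$, $[\rho u\cdot n]=0$, $[\mathbb Tn]=(\kappa/c)u$.
3. **Subcritical holes.** In the setting of [17] one has $\sigma=0$.

The coefficient satisfies $2\pi\mu\le\kappa<4\pi\mu$ and does not depend on $c_p$. Hence it does not approach Allaire's value $4\pi\mu$ if the Mach number is sent to zero after homogenization.

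### 1.4 Method

Our argument shares two features with that of Gahn and Neuss-Radu [12] for thin porous layers. They express the force exerted by the microstructure through a cell problem driven by the trace of the bulk velocity. They also control traces on oscillating surfaces uniformly by a bulk Sobolev norm of order less than one. We adapt this trace estimate to the circles $\partial B(x_i,d)$.

Our cell problem is the Lamé system, with no pressure. Its solution is not divergence free, so we must show that the pressure near the holes does not contribute to the drag. This is the main new step (Proposition 4). The natural bound $p\lesssim1/(L|x-x_i|)$ is exactly borderline. We improve on it with a Lyapunov functional for the transport of density, which gives a contraction from smaller scales to larger ones.

## 2. Preliminaries

Constants in $\lesssim$ and $O(\cdot)$ are independent of $a$ and of the hole, and $a$ is small. Put
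$$\nu=\mu+\eta,\qquad\theta=\frac{2\mu}{\mu+\nu}\in(0,1],\qquad G=\nu\operatorname{div}u-p,$$
so that $\kappa=2\pi\nu\theta$. We use the scales
$$\ell=(\log L)^2,\qquad\Lambda=e^\ell,\qquad R=e^{-\sqrt L},\qquad a_1=a\Lambda^3.$$
A quantity is *negligible* if it is $O(L^{-j})$ for every $j$. For fixed $c,C>0$, both $\Lambda^{-c}$ and $\Lambda^CR^c$ are negligible. We often drop the index $a$.

**Energy bounds.** By (2) and Gronwall's lemma,
$$\|\rho\|_{L^\infty L^\gamma}+\|\rho|u|^2\|_{L^\infty L^1}+\|\nabla u\|_{L^2L^2}\lesssim1.$$
Since $N\lesssim L$, the numbers
$$D_i=\Big(\frac1L+\int_0^T\!\!\int_{B(x_i,d)}|\nabla u|^2\Big)^{1/2}\quad\text{satisfy}\quad L^{-1/2}\le D_i\lesssim1,\qquad\sum_iD_i\lesssim\sqrt L.\tag{5}$$
The planar Sobolev inequality gives
$$\|u\|_{2L}\lesssim\sqrt L\,\|\nabla u\|_2,\qquad\|u\|_{L^2(B(x,r))}\lesssim\sqrt L\,r\,\|\nabla u\|_2\quad(a\le r\le1).\tag{6}$$
Because $\gamma>2$, Hölder's inequality gives $\delta\in(0,1)$ such that, for measurable $E\subset\Omega$,
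$$\|\rho u\|_{L^2L^2(E)}+\|\rho|u|^2\|_{L^1L^2(E)}+\|\rho+\rho|u|\|_{L^\infty L^1(E)}\lesssim|E|^\delta.\tag{7}$$
By mollification, the momentum equation therefore admits all bounded test functions $\varphi\in L^\infty H^1$, compactly supported in $[0,T)\times\Omega_a$, with $\partial_t\varphi\in L^2L^2$ and $\operatorname{div}\varphi\in L^\infty$.

**Two identities.** For compactly supported $\varphi\in H^1$,
$$\int\mathbb S(\nabla u):\nabla\varphi=\int\big(\nu\operatorname{div}u\operatorname{div}\varphi+\mu\operatorname{curl}u\operatorname{curl}\varphi\big).\tag{8}$$
Since $\rho$ and $\nabla u$ lie in $L^2L^2$, the DiPerna–Lions commutator lemma [7] gives
$$\partial_tH+\operatorname{div}(Hu)=u\cdot\nabla_xH-(\rho\,\partial_\rho H-H)\operatorname{div}u\tag{9}$$
for every $C^1$ function $H(x,\rho)$ with $\partial_\rho H$ and $\nabla_xH/(1+\rho)$ bounded.

**Circular means.** When studying one hole, we put $x_i=0$, $D=D_i$ and $B_r=B(0,r)$. Let $U(r)$ be the mean of $u$ over $\partial B_r$, and write $\|\cdot\|_{B_d}$ for the $L^2(B_d)$ norm. For $a\le s\le r\le d$,
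$$\begin{gathered}|U(r)-U(s)|\lesssim\sqrt{\log(r/s)}\,\|\nabla u\|_{B_d},\qquad|U(a_1)|\lesssim\sqrt\ell\,\|\nabla u\|_{B_d},\\ \Big\|\frac{u-U(s)}{|x|}\Big\|_{L^2(B_r\setminus B_s)}\lesssim(1+\log(r/s))\,\|\nabla u\|_{B_d}.\end{gathered}\tag{10}$$
The first bound is Cauchy–Schwarz. The second also uses the trace and Poincaré inequalities in $B_a$, where $u$ vanishes on a disc of radius $c_0a$. The third follows from the first and Poincaré's inequality on circles.

**Traces.** Let $\hat\sigma_a$ be obtained from $\sigma_a$ by spreading each point mass uniformly over $\partial B(x_i,d)$. The next lemma is our version of the uniform trace inequality of [12].

**Lemma 2.** *Let $1-\alpha/2<\varsigma<1$. Then*
$$\|v\|_{L^2(\hat\sigma_a)}+\|v\|_{L^2(\sigma)}\lesssim\|v\|_{H^\varsigma(\mathbb R^2)}.$$
*If $v_a\rightharpoonup v$ in $L^2H^1_0(\Omega)$ and $\varphi_a\to\varphi$ in $C([0,T]\times\overline\Omega)$, then*
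$$\iint v_a\cdot\varphi_a\,d\hat\sigma_a\,dt\to\iint v\cdot\varphi\,d\sigma\,dt.$$

*Proof.* We have $\hat\sigma_a(B(x,r))\lesssim r^\alpha$ for all $r>0$. For $r\ge d$ this follows from (H). For $r<d$ the disc meets boundedly many circles, each contributing $O(r/(dL))=O(r^\alpha)$. Since $\hat\sigma_a\rightharpoonup\sigma$, the same bound holds for $\sigma$.

Let $\mathfrak m$ be one of these measures, and let $v$ have Fourier support in $B_{2^j}$. Then $v=v*\psi_j$, where $\psi_j=4^j\psi(2^j\cdot)$ for a fixed Schwartz function $\psi$. Hence
$$\int|v|^2d\mathfrak m\lesssim\int|v|^2\,(|\psi_j|*\mathfrak m)\,dx\lesssim2^{j(2-\alpha)}\|v\|_2^2.$$
Summing a Littlewood–Paley decomposition proves the inequality.

Spatial mollification at scale $\tau$ changes $v_a$ and $v$ by $O(\tau^{1-\varsigma})$ in $L^2H^\varsigma$. For the mollified functions, $x\mapsto\int_0^Tv_a\cdot\varphi_a\,dt$ converges uniformly. Let $a\to0$ and then $\tau\to0$. ∎

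## 3. The cell corrector

**Lemma 3.** *Let $s\le d$ and $\lambda=\log(s/a_1)\ge2$. There is a Lipschitz symmetric matrix field $W=W_s$ with $W=0$ on $B_{a_1}$, $W=I$ outside $B_s$, $|W|\lesssim1$ and $|\nabla W|\lesssim1/(\lambda|x|)$, such that for $\xi\in\mathbb R^2$*
$$\operatorname{div}(W\xi)=\frac\theta\lambda\,\frac{\xi\cdot x}{|x|^2}\,\mathbf 1_{\{a_1<|x|<s\}}.\tag{11}$$
*For every $u\in H_0^1(\Omega_a)$,*
$$\int\mathbb S(\nabla u):\nabla(W\xi)=\frac\kappa\lambda U(s)\cdot\xi+O\Big(\frac{\sqrt\ell}\lambda|\xi|\,\|\nabla u\|_{B_d}\Big).\tag{12}$$

*Proof.* Put $\tau=\log(|x|/a_1)$ and $n=x/|x|$. Choose a Lipschitz function $j(\tau)$ supported in $[0,\lambda]$ with
$$j=\frac{\theta-1}{2\lambda}\ \text{ on }[1,\lambda-1],\qquad\int j\,d\tau=\frac{\theta-1}2,\qquad|j|+|j'|\lesssim\frac1\lambda.$$
Define $F$ by $F(0)=0$ and $F'=(\theta/\lambda)\mathbf 1_{(0,\lambda)}-j'-2j$. Then $F=1$ for $\tau\ge\lambda$. Set
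$$W=FI+j\,(2n\otimes n-I).$$
In polar coordinates one computes
$$\operatorname{div}(W\xi)=(F'+j'+2j)\frac{\xi\cdot n}{|x|},\qquad\operatorname{curl}(W\xi)=(F'-j'-2j)\frac{\xi\cdot n^\perp}{|x|}.$$
This gives (11).

On $[1,\lambda-1]$ we have $\mu(F'-j'-2j)=\mu(2-\theta)/\lambda=\nu\theta/\lambda$. The two end intervals contribute $O(|\xi|\|\nabla u\|_{B_d}/\lambda)$. Up to this error, (8) shows that the left side of (12) equals
$$\frac{\nu\theta}\lambda\int_{a_1<|x|<s}\frac{(\xi\cdot n)\operatorname{div}u+(\xi\cdot n^\perp)\operatorname{curl}u}{|x|}\,dx=\frac{2\pi\nu\theta}\lambda\,(U(s)-U(a_1))\cdot\xi.$$
The equality follows by integrating by parts in the angle. Now use (10). ∎

## 4. The pressure near one hole

By (11), the pressure acts on the corrector through
$$\Pi_s(t)=\int_{a_1<|x|<s}p\,\frac x{|x|^2}\,dx.$$
In view of (5), we need $\int_0^T|\Pi_s|\,dt=o(\sqrt L)\,D$.

**Proposition 4.** *For $s_*=R^4/(4\Lambda)$,*
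$$\int_0^T|\Pi_{s_*}|\,dt\lesssim\ell^3L^{0.49}D.$$

Throughout this section, expressions containing $e^{-k/p}$ are set to zero where $p=0$.

### 4.1 Local test functions

Put
$$|\!|\!|\varphi|\!|\!|=\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^\infty L^2}+\|\partial_t\varphi\|_{L^2L^2}.$$
Suppose $\varphi$ vanishes near the hole and outside $B_R$, and $\operatorname{div}\varphi$ is bounded. Test the momentum equation with $\vartheta(t)\varphi$, where $\vartheta\uparrow\mathbf 1_{(0,T)}$ and $\int|\vartheta'|\le2$. By (7),
$$\Big|\int_0^T\!\!\int\mathbb T:\nabla\varphi\Big|\lesssim R^\delta\,|\!|\!|\varphi|\!|\!|.\tag{13}$$

Next, suppose $|h|\lesssim1$ and $\partial_th+\operatorname{div}(hu)=h_1$, with $h,h_1$ supported in $B_{\bar r}$ and $a\le\bar r\le R/4$. Let $v=\nabla\Delta^{-1}h$, the convolution of $h$ with $x/(2\pi|x|^2)$. Then
$$\begin{gathered}\|v\|_{L^\infty}+\|\nabla v\|_{L^\infty L^2}\lesssim\bar r,\qquad\|v\|_{L^\infty L^2(B_R)}\lesssim\sqrt L\,\bar r^2,\\ \|\partial_tv\|_{L^2L^2(B_R)}\lesssim\sqrt L\,\bar r\,(1+\|h_1\|_{L^2L^2}).\end{gathered}\tag{14}$$
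These follow from (6), the $L^2$ boundedness of $\nabla^2\Delta^{-1}$, and the estimate $\|\nabla\Delta^{-1}h_1\|_{L^2(B_R)}\lesssim\sqrt L\,\bar r\|h_1\|_2$. For the last estimate, use Young's inequality on $B_{2\bar r}$ and the decay of the kernel outside.

Fix a standard cutoff $\omega\in C_c^\infty(B_R)$ equal to $1$ on $B_{R/2}$. Since $|v||\nabla\omega|\lesssim\bar r^2/R^2$, identity (8) gives
$$\int\mathbb T:\nabla(\omega v)=\int Gh+O\Big(\frac{\bar r^2}{R^2}(1+\|\nabla u\|_2)\Big).\tag{15}$$

### 4.2 The borderline estimate

Let $A_r=\{r\le|x|\le2r\}$.

**Lemma 5.** *For $16a\le r\le R^3$ and $0<k\le\Lambda^2/r$,*
$$\int_0^T\!\!\int_{A_r}p\,e^{-k/p}\lesssim\frac{D^2}k,\qquad\int_0^T\!\!\int_{A_r}p\lesssim r.\tag{16}$$

*Proof.* Take a standard cutoff $\zeta$ equal to $1$ on $A_r$ and supported in $\{r/2\le|x|\le4r\}$. Put $h=\zeta e^{-k/p}$ and $v=\nabla\Delta^{-1}h$. By (9) and (6), $\|h_1\|_{L^2L^2}\lesssim\sqrt L$.

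In $B_{r/2}$ the field $v$ is divergence free, so $v=\nabla^\perp\Psi$ there, with $\Psi$ of mean zero. Take a cutoff $\zeta_1\in C_c^\infty(B_{r/4})$ equal to $1$ on $B_{r/8}$, and set
$$\varphi=\omega v-\nabla^\perp(\zeta_1\Psi).$$
This field vanishes near the hole. By (14) and Poincaré's inequality, $|\!|\!|\varphi|\!|\!|\lesssim Lr$. Also
$$\|\nabla\nabla^\perp(\zeta_1\Psi)\|_2\lesssim\|\nabla v\|_2+r^{-1}\|v\|_{L^2(B_{r/2})}\lesssim\|h\|_2.$$
The correction is divergence free, so (13) and (15) give
$$\iint ph\lesssim D\,\|h\|_{L^2L^2}+LR^\delta r.$$
Since $h^2\le ph/k$, Young's inequality yields
$$\iint ph\lesssim D^2/k+LR^\delta r\lesssim D^2/k.$$
For the second claim, take $k=1/r$ and use $p\le k+3pe^{-k/p}$. ∎

### 4.3 Decomposition into pressure levels

Put
$$\beta=1-\frac1\gamma>\frac12,\qquad g(y)=y^\beta e^{-y},\qquad c_\beta=\max g=(\beta/e)^\beta.$$
The quantity
$$\frac{\Gamma(1+\beta)}{c_\beta}=\int_{-\beta}^\infty(1+t/\beta)^\beta e^{-t}\,dt$$
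increases with $\beta$. Evaluating it at $\beta=1/2$ gives
$$\frac{c_\beta}{\Gamma(1+\beta)}\le\sqrt{\frac2{\pi e}}<0.485.\tag{17}$$
The proof of Proposition 4 depends on this number being less than $1/2$.

**Lemma 6.** *Let $y:\mathbb R^2\to(0,\infty]$ and $\chi:\mathbb R^2\to[0,1]$ be measurable, with $\chi$ compactly supported. Then*
$$\Big|\int\chi\,g(y)\frac x{|x|^2}\,dx\Big|^2\le2\pi c_\beta\int\chi\,\frac{g(y)}y\,dx.$$

*Proof.* If $z>0$ and $y=1/z+t$ with $t>0$, then
$$g(y)(z-1/y)=ze^{-1/z}\,y^{\beta-1}te^{-t}\le c_\beta\,ze^{-1/z}.$$
In all other cases the left side is nonpositive.

Take $z(x)=\xi\cdot x/|x|^2$. For $t>0$, the set $\{z>t\}$ is a disc of area $\pi|\xi|^2/(4t^2)$. Hence
$$\int_{\{z>0\}}ze^{-1/z}\,dx=\frac{\pi|\xi|^2}2\int_0^\infty t^{-2}e^{-1/t}\,dt=\frac{\pi|\xi|^2}2.$$
Writing $V=\int\chi g(y)\,x/|x|^2\,dx$, we get
$$\xi\cdot V\le\int\chi\,\frac{g(y)}y\,dx+\frac{\pi c_\beta}2|\xi|^2.$$
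Choose $\xi=V/(\pi c_\beta)$. ∎

For $r_0:=a\Lambda^2\le r\le R^4$, define
$$\mathcal N_r=\{r/\Lambda\le|x|\le\Lambda r\},\qquad M_r(t)=\int_{\mathcal N_r}(rp)^{1/\gamma}e^{-1/(rp)}\,dx,$$
$$Y(r)=\frac1r\int_0^T\sqrt{M_r}\,dt,\qquad Z(r)=\int_{r_0}^rY(r')\frac{dr'}{r'}.$$
Since $\gamma>2$, the function $b_r=(rp)^{1/\gamma}e^{-1/(2rp)}$ satisfies $b_r\lesssim rp\,e^{-1/(4rp)}$ and $b_r^2\lesssim rp$. Applying Lemma 5 on $O(\ell)$ annuli gives
$$\int_0^T\!\!\int_{r/(2\Lambda)\le|x|\le2\Lambda r}b_r\lesssim\ell D^2r^2,\qquad\text{and hence}\qquad Y(r)\lesssim\sqrt\ell\,D.\tag{18}$$

In the next two lemmas we set
$$s=\frac r{4\Lambda},\qquad\lambda=\log\frac s{a_1},$$
and assume $r\le R^4$ and $\lambda\ge\ell^2$. Note that $D/\lambda\ge L^{-3/2}$, so negligible terms are $O(D/\lambda)$.

**Lemma 7.** *Up to a negligible error,*
$$\int_0^T|\Pi_s|\,dt\le\frac{\sqrt{2\pi c_\beta}}{\Gamma(1+\beta)}\,Z(r).$$

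*Proof.* Insert into $\Pi_s$ the identity
$$\Gamma(1+\beta)\,p=\int_0^\infty g\Big(\frac1{r'p}\Big)\frac{dr'}{r'^2}.$$
For $a_1<|x|<s$, the range $|x|/\Lambda\le r'\le\Lambda|x|$ lies in $[r_0,r]$, and it is exactly the range where $x\in\mathcal N_{r'}$. By Fubini's theorem and Lemma 6, this range contributes at most $\sqrt{2\pi c_\beta}\,Z(r)$ to $\Gamma(1+\beta)\int|\Pi_s|\,dt$.

The integral over the remaining $r'$ is
$$\lesssim\frac1{\Lambda|x|}+p\exp\Big(-\frac\Lambda{2|x|p}\Big).$$
Divide by $|x|$ and integrate over $(0,T)\times A_\tau$. Lemma 5 with $k=\Lambda/(4\tau)$ bounds the result by $C/\Lambda$. There are $O(L)$ such annuli, so the total is negligible. ∎

### 4.4 The Lyapunov estimate

**Lemma 8.**
$$\Big(1-\frac C\ell\Big)Y(r)\le\frac\theta\lambda\sqrt{\frac{c_\beta}{2\pi}}\int_0^T|\Pi_s|\,dt+\frac{C\ell D}\lambda.$$

*Proof.* **Step 1: transport.** Let $\zeta$ be a radial cutoff equal to $1$ on $\mathcal N_r$, supported in $\{2s\le|x|\le2\Lambda r\}$, with $|\nabla\zeta|\lesssim1/|x|$. Define
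$$\chi=\zeta^L,\qquad k(x)=\frac1r\Big(\frac{|x|}s\Big)^{-\gamma\theta/\lambda},\qquad y=\frac{k(x)}p,\qquad b=(rp)^{1/\gamma}e^{-y},$$
$$h=\chi yb,\qquad\Phi(t)=\int\chi b,\qquad V(t)=\int h\,\frac x{|x|^2}.$$
The dependence of $k$ on $x$ is chosen to cancel the mean velocity $U(s)$ in Step 4.

Since $\lambda\ge\ell^2$, we have $1-C/\ell\le rk\le1$ on $\operatorname{supp}\chi$. In particular $b\le b_r$ there. Also $h=\chi(rk)^{1/\gamma}g(y)$. By Lemma 6 and (18),
$$0\le h\lesssim1,\qquad\|h\|_2^2\lesssim\Phi,\qquad|V|^2\le2\pi c_\beta\Phi,\qquad M_r\le\Phi,\qquad\int_0^T\Phi\,dt\lesssim\ell r^2.\tag{19}$$

We have
$$\rho\,\partial_\rho b-b=\gamma yb,\qquad\nabla_xb=\frac{\gamma\theta}\lambda\,yb\,\frac x{|x|^2},\qquad hp=\chi kb.$$
Apply (9) to $\chi b$, integrate in $x$, and substitute $\nu\operatorname{div}u=p+G$. This gives
$$\frac\nu\gamma\Phi'+\int\chi kb=-\int Gh+\frac{\nu\theta}\lambda\int h\,\frac{u\cdot x}{|x|^2}+\frac\nu\gamma\int b\,u\cdot\nabla\chi.\tag{20}$$
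We will multiply this identity by
$$w(t)=(\Phi+\epsilon)^{-1/2}\le L^2/r,\qquad\text{where }\epsilon=r^2/L^4.$$

**Step 2: the cutoff term.** Note that $\|b\|_2\lesssim1$ and $\epsilon^{-1/L}\lesssim1$. Hölder's inequality and (6) give
$$\int\zeta^{L-1}b|u|\le\Phi^{1-1/L}\|b\|_2^{1/L}\|u\|_{2L}\lesssim\sqrt L\,(\Phi+\epsilon)\|\nabla u\|_2.\tag{21}$$
The gradient $\nabla\chi$ is supported in $A_{\Lambda r}\cup A_{2s}$. On the outer annulus, (21) and (19) give
$$\int_0^Tw\int_{A_{\Lambda r}}b|u||\nabla\chi|\lesssim\frac{L^{3/2}}{\Lambda r}\Big(\int_0^T(\Phi+\epsilon)\,dt\Big)^{1/2}\lesssim\frac{L^{3/2}\sqrt\ell}\Lambda.$$
On the inner annulus, $b^2\lesssim rp$, (16) and (6) give
$$\int_0^Tw\int_{A_{2s}}b|u||\nabla\chi|\lesssim\frac{L^2}r\cdot\frac Ls\cdot\sqrt{rs}\cdot\sqrt L\,s\lesssim\frac{L^{7/2}}{\sqrt\Lambda}.$$
Both contributions are negligible.

We also need a crude bound on $w'$. By (9), (6) and (21),
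$$|\Phi'|\lesssim\int h\Big(|\nabla u|+\frac{|u|}s\Big)+\int b|u||\nabla\chi|\lesssim\frac{\Lambda^5}r(\Phi+\epsilon)\|\nabla u\|_2.$$
Therefore
$$|w'|\lesssim\Lambda^6r^{-2}\|\nabla u\|_2.\tag{22}$$

**Step 3: the momentum equation.** Let $v=\nabla\Delta^{-1}h$. By (9), $|h_1|\lesssim|\nabla u|+L|u|/s$ on $B_{2\Lambda r}$, so $\|h_1\|_{L^2L^2}\lesssim\Lambda^3$. Since $h$ is supported in $\{2s\le|x|\le2\Lambda r\}$,
$$v(t,0)=-\frac{V(t)}{2\pi},\qquad|\nabla v|\lesssim\ell\ \text{ on }B_s.$$

Set $\varphi=\omega W_sv$. By (14) and (22), $|\!|\!|w\varphi|\!|\!|\lesssim\Lambda^9$. Thus (13) shows that $\int_0^Tw\int\mathbb T:\nabla\varphi$ is negligible.

Now decompose
$$\varphi=\omega v+(W_s-I)v(t,0)+(W_s-I)(v-v(t,0)).$$
The last field is supported in $\overline B_s$, has gradient $O(\ell)$, and is divergence free in $B_{a_1}$. By (16), its pairing with $\mathbb T$ is $O(\ell s)$ in $L^1(0,T)$. This remains negligible after multiplication by $w\le L^2/r$, and so does the error in (15).

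Apply (15) to the first field and Lemma 3 to the second. Since $\kappa=2\pi\nu\theta$ and $w|V|\lesssim1$, we obtain
$$\int_0^Tw\int Gh=\int_0^Tw\Big(\frac{\nu\theta}\lambda U(s)-\frac\theta{2\pi\lambda}\Pi_s\Big)\cdot V\,dt+O\Big(\frac{\sqrt\ell\,D}\lambda\Big).\tag{23}$$

**Step 4: cancellation.** By (10) and (19),
$$w\,\Big|\int h\,\frac{u\cdot x}{|x|^2}-U(s)\cdot V\Big|\lesssim w\,\|h\|_2\,\ell\,\|\nabla u\|_{B_d}\lesssim\ell\,\|\nabla u\|_{B_d}.$$
Multiply (20) by $w$, integrate in time and insert (23). The terms containing $U(s)$ cancel. The term $\int_0^Tw\Phi'\,dt=2\big[\sqrt{\Phi+\epsilon}\,\big]_0^T$ is negligible, because $\Phi\lesssim r^{1/\gamma}$. We are left with
$$\int_0^Tw\int\chi kb\le\frac\theta{2\pi\lambda}\int_0^Tw|V||\Pi_s|\,dt+\frac{C\ell D}\lambda.$$
On the right, $w|V|\le\sqrt{2\pi c_\beta}$. On the left, $k\ge(1-C/\ell)/r$ and
$$w\Phi\ge\sqrt\Phi-\sqrt\epsilon\ge\sqrt{M_r}-r/L^2.$$
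Since $L^{-2}\le D/\lambda$, the lemma follows. ∎

### 4.5 Proof of Proposition 4

Regard $Z$ as a function of $\lambda=\log(r/(4\Lambda a_1))$, so that $dZ/d\lambda=Y$. Lemmas 7 and 8, together with (17) and $\theta\le1$, give
$$\frac{dZ}{d\lambda}\le\frac{0.49}\lambda\,(Z+C\ell D)\qquad(\lambda\ge\ell^2,\ r\le R^4).$$
At $\lambda=\ell^2$, estimate (18) gives $Z\lesssim\ell^{5/2}D$. Integrating, and using $\lambda\le L$, we get $Z(r)\lesssim\ell^3L^{0.49}D$ at $r=R^4$. Lemma 7 finishes the proof. ∎

## 5. Proof of Theorem 1

From now on $s=s_*$, so that $\lambda=L-O(\sqrt L)$. Put
$$E_a=\bigcup_iB(x_i,s),\qquad p_a^\flat=p_a\mathbf 1_{\Omega\setminus E_a}.$$
Let $\mathcal W_a=W_s(\cdot-x_i)$ on $B(x_i,s)$ and $\mathcal W_a=I$ elsewhere. Then $|E_a|\to0$, and $\mathcal W_a$ is bounded in $L^\infty\cap H^1(\Omega)$.

Write $\Pi^i$ for the moment $\Pi_s$ at the $i$-th hole. Proposition 4 and (5) give
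$$\frac1\lambda\sum_i\int_0^T|\Pi^i|\,dt\lesssim\ell^3L^{-0.01}\to0.\tag{24}$$

### 5.1 The equation on the whole domain

Call a family $\varphi_a$ *controlled* if:

- it is supported in a fixed compact subset of $[0,T)\times\Omega$;
- it is bounded in $L^\infty W^{1,4}$, and $\partial_t\varphi_a$ is bounded in $L^2L^2$;
- $|\nabla\varphi_a|\lesssim s^{-1/2}$ on $E_a$;
- each $\operatorname{div}\varphi_a$ is bounded, not necessarily uniformly in $a$.

**Lemma 9.** *Let $\varphi_a$ be controlled. For every bounded sequence $\tilde u_a\in L^2H_0^1(\Omega_a)$,*
$$\iint\mathbb S(\nabla\tilde u_a):\nabla(\mathcal W_a\varphi_a)=\iint\mathbb S(\nabla\tilde u_a):\nabla\varphi_a+\kappa\iint\tilde u_a\cdot\varphi_a\,d\hat\sigma_a\,dt+o(1).\tag{25}$$
*Moreover,*
$$\begin{aligned}&\iint\Big(\rho_au_a\cdot\partial_t\varphi_a+\big(\rho_au_a\otimes u_a-\mathbb S(\nabla u_a)\big):\nabla\varphi_a+p_a^\flat\operatorname{div}\varphi_a+\rho_af\cdot\varphi_a\Big)\\&\qquad+\int m_{0,a}\cdot\varphi_a(0)=\kappa\iint u_a\cdot\varphi_a\,d\hat\sigma_a\,dt+o(1).\end{aligned}\tag{26}$$
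*The errors are uniform over families obeying the same bounds.*

*Proof.* In $B(x_i,s)$ write $\varphi_a=\varphi_a(t,x_i)+(\varphi_a-\varphi_a(t,x_i))$. The second part, multiplied by $\mathcal W_a$ or $\mathcal W_a-I$, has gradient $O(s^{-1/2})$. Its total contribution to the viscous term is $O(Ns^{1/2})$. The same holds for the pressure term, by (16) and because $\mathcal W_a=0$ on $B(x_i,a_1)$.

For the constant part, (11) and (24) give
$$\iint p_a\operatorname{div}(\mathcal W_a\varphi_a)=\iint p_a^\flat\operatorname{div}\varphi_a+o(1).$$
By (12), the viscous contribution of the constant part is
$$\frac\kappa\lambda\sum_i\int_0^T\tilde U_i(s)\cdot\varphi_a(t,x_i)\,dt+O\big(\sqrt{\ell/L}\big),$$
where $\tilde U_i$ denotes the circular means of $\tilde u_a$ about $x_i$. By (10), replacing $\tilde U_i(s)$ by $\tilde U_i(d)$ costs $O(L^{-1/4})$. Also $\lambda/L\to1$, and $\varphi_a$ oscillates by $O(\sqrt d)$ on $B(x_i,d)$. With Lemma 2, this proves (25).

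Finally, test the momentum equation with $\mathcal W_a\varphi_a$. In the inertial, force and initial terms, replacing $\mathcal W_a\varphi_a$ by $\varphi_a$ costs $o(1)$, by (7) with $E=E_a$ and by (3). This proves (26). ∎

### 5.2 Compactness of the momentum

We pass to subsequences without comment. We have $u_a\rightharpoonup u$ in $L^2H_0^1$. The continuity equation gives $\rho_a\to\rho$ in $C([0,T];L^\gamma_{\rm weak})$, hence strongly in $L^2H^{-1}$. Thus $\rho_au_a\rightharpoonup\rho u$, and the continuity equation passes to the limit.

For $\phi\in C_c^\infty(\Omega)$, the splitting in Lemma 9 gives
$$\Big|\int p_a\operatorname{div}(\mathcal W_a\phi)\Big|\lesssim\Big(1+\frac1\lambda\sum_i|\Pi^i(t)|\Big)\|\phi\|_{C^1}.$$
By (24) and (7), $\partial_t(\mathcal W_a\rho_au_a)$ is therefore bounded in $L^1H^{-3}$. The functions $\mathcal W_a\rho_au_a$ are bounded in $L^2L^2$, so they are relatively compact in $L^2H^{-1}$ by the Aubin–Lions–Simon lemma [20, Corollary 4].

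By (7), $(\mathcal W_a-I)\rho_au_a\to0$ in $L^2L^2$. We conclude that
$$\rho_au_a\to\rho u\ \text{ in }L^2H^{-1},\qquad\rho_au_a\otimes u_a\rightharpoonup\rho u\otimes u\ \text{ in }L^2L^{4/3}.\tag{27}$$

### 5.3 Integrability of the pressure

Choose standard cutoffs $\chi_a$ that vanish on each $B(x_i,2s)$ and equal $1$ outside the discs $B(x_i,4s)$. Then $\|\nabla\chi_a\|_{3/2}\to0$.

Let $b\in C^1([0,\infty))$ be nondecreasing and eventually constant, with $b(0)=0$. Put $h_a=\chi_ab(\rho_a)$ and $v_a=\nabla\Delta^{-1}h_a$. By (9),
$$\partial_th_a+\operatorname{div}(h_au_a)=h_{1,a}:=\chi_a\big(b(\rho_a)-\rho_ab'(\rho_a)\big)\operatorname{div}u_a+b(\rho_a)\,u_a\cdot\nabla\chi_a.\tag{28}$$

Suppose $b(z)+zb'(z)\le C_1(1+z)^{1/4}$. Then $h_a$ is bounded in $L^\infty L^8$, $h_au_a$ in $L^2L^2$, and $h_{1,a}$ in $L^2L^{6/5}$. Since $v_a$ is harmonic in $B(x_i,2s)$, we have $|\nabla v_a|\lesssim s^{-1/2}\|\nabla v_a\|_4$ on $E_a$. Hence, for $0\le\psi\in C_c^\infty([0,T)\times\Omega)$, the family $\psi v_a$ is controlled, with bounds depending only on $C_1$ and $\psi$.

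Insert $\psi v_a$ in (26). Every term other than $\iint\psi\chi_ap_ab(\rho_a)$ is bounded, so this term is bounded too. Letting $b(z)\uparrow(1+z)^{1/4}-1$ gives
$$\iint\psi\,\chi_a\,\rho_a^{\gamma+1/4}\lesssim1.$$
Thus $\chi_ap_a$ is equi-integrable on compact subsets of $[0,T)\times\Omega$. By (16), $p_a^\flat-\chi_ap_a\to0$ in $L^1L^1$.

Since $\chi_a\to1$ in measure, the sequences $p_a^\flat$, $h_a$ and $p_a^\flat h_a$ converge weakly in $L^1_{\rm loc}$ to $\overline p$, $\overline b$ and $\overline{pb}$. These are the averages of $p$, $b$ and $pb$ with respect to the Young measure of $\rho_a$. As $p$ and $b$ are nondecreasing,
$$\overline{pb}\ge\overline p\,\overline b.\tag{29}$$

Taking a fixed smooth test function in (26), and using (27) and Lemma 2, we obtain (4) with $\overline p$ in place of $p$.

### 5.4 Strong convergence of the density

We use the effective viscous flux argument of Lions and Feireisl [14, 10]. Fix $b$ as above and $\psi\in C_c^\infty((0,T)\times\Omega)$.

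By (28), $h_a\to\overline b$ in $C([0,T];L^q_{\rm weak})$ for all $q<\infty$. Hence $v_a\to v:=\nabla\Delta^{-1}\overline b$ uniformly on $[0,T]\times\overline\Omega$. Equation (28) passes to the limit, with the weak limit of $h_{1,a}$ on the right.

Compare (26) for $\psi v_a$ with the limit equation tested by $\psi v$, which is admissible by mollification. The terms in which $v_a$ is not differentiated converge to their counterparts. This includes the friction term, by Lemma 2.

With $\mathcal R=\nabla^2\Delta^{-1}$ and $J_a=\psi\rho_au_a$, the remaining inertial terms are
$$\iint J_a\cdot\nabla\Delta^{-1}h_{1,a}+\iint u_a\cdot\big(\mathcal R[h_a]J_a-h_a\mathcal R[J_a]\big).$$
The first integral converges by (27). Indeed, the first summand of $h_{1,a}$ is bounded in $L^2L^2$, and the second tends to zero in $L^2L^{6/5}$.

For the second integral we use the div–curl lemma [9, Theorem 10.27]. It states that the bracket is weakly continuous from $L^{q_1}\times L^{q_2}$ to $L^{q_3}$ when $1/q_1+1/q_2=1/q_3<1$. For a.e. $t$, (27) gives $J_a(t)\rightharpoonup\psi\rho u(t)$ in $L^{2\gamma/(\gamma+1)}$. So the bracket converges weakly in $L^{4/3}$ for a.e. $t$, and it is bounded in $L^\infty L^{4/3}$. It therefore converges strongly in $L^2H^{-1}(\Omega)$, and the second integral converges too.

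Only the pressure and viscous terms remain. Writing bars for weak limits and using (8) and (29), we obtain
$$\nu\big(\overline{b(\rho)\operatorname{div}u}-\overline b\operatorname{div}u\big)=\overline{pb}-\overline p\,\overline b\ge0\quad\text{a.e.}$$
Let $b$ run through truncations of the identity. Since $\gamma>2$, the differences $b(\rho_a)-\rho_a$ tend to zero in $L^2L^2$, uniformly in $a$. Hence
$$\overline{\rho\operatorname{div}u}\ge\rho\operatorname{div}u.$$

Both $\rho_a$ and $\rho$ are renormalized solutions of the continuity equation [7], and the initial densities converge strongly. Therefore, for a.e. $\tau$,
$$\int_\Omega\big(\overline{\rho\log\rho}-\rho\log\rho\big)(\tau)=-\int_0^\tau\!\!\int_\Omega\big(\overline{\rho\operatorname{div}u}-\rho\operatorname{div}u\big)\le0.$$
By strict convexity, the Young measure of $\rho_a$ is a Dirac mass. Thus $\rho_a\to\rho$ in $L^q$ for $q<\gamma$, and $\overline p=c_p\rho^\gamma$. This proves (4).

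### 5.5 The energy inequality

Fix $\tau$ and put
$$Q(v,\varphi)=\int_0^\tau\!\!\int\mathbb S(\nabla v):\nabla\varphi,\qquad Q_\sigma(v,\varphi)=Q(v,\varphi)+\kappa\int_0^\tau\!\!\int v\cdot\varphi\,d\sigma\,dt.$$
For $\varphi\in C_c^\infty((0,\tau)\times\Omega)$, nonnegativity of $Q$ gives
$$Q(u_a,u_a)\ge2Q(u_a,\mathcal W_a\varphi)-Q(\mathcal W_a\varphi,\mathcal W_a\varphi).$$
Apply (25) and Lemma 2, first with $\tilde u_a=u_a$ and then with $\tilde u_a=\mathcal W_a\varphi\rightharpoonup\varphi$. The right side tends to $2Q_\sigma(u,\varphi)-Q_\sigma(\varphi,\varphi)$. Letting $\varphi\to u$ in $L^2(0,\tau;H_0^1)$ yields
$$\liminf_{a\to0}Q(u_a,u_a)\ge Q_\sigma(u,u).$$

The right side of (2) converges. After integration against a nonnegative function of $\tau$, the kinetic and potential energies are lower semicontinuous, by (27) and Fatou's lemma. This gives the stated energy inequality and completes the proof of Theorem 1. ∎
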